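\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Nb}{\overline{\mathbb N}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\W}{\mathbb W}
\newcommand{\law}{\mathcal L}
\newcommand{\pp}{\mathrm{pp}}
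\newcommand{\Cpl}{\mathrm{Cpl}_{\mathrm{bc}}}
\newcommand{\BW}{\mathcal W_{\mathrm{bc}}}
\newcommand{\dist}{\mathrm{dist}}

\title{Weakly Brownian factors of Brownian filtrations are Brownian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G07, 60G44, 60J65, 60B10}
\keywords{Brownian filtration, immersion, prediction process, adapted distribution, bicausal coupling}

\begin{document}

\begin{abstract}
A filtration is Brownian if a Brownian motion generates it. It is weakly Brownian if all its martingales are stochastic integrals with respect to one Brownian motion. Dubins--Feldman--Smorodinsky--Tsirelson and Tsirelson showed that the second property does not imply the first. Their counterexamples cannot even be immersed in a Brownian filtration.

We prove that this is the only obstruction. A weakly Brownian filtration of dimension $d\le\infty$ which can be immersed in a Brownian filtration, of whatever dimension, is generated by a $d$-dimensional Brownian motion. This is the continuous-time counterpart of theorems of Vershik and Ornstein.

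The proof encodes a filtration by a prediction process and gives an intrinsic criterion. Every weakly Brownian filtration is the limit of its time discretizations in the adapted weak topology. It is Brownian if and only if the convergence also holds in bicausal distance.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline}

The aim of this article is to decide when a filtration is generated by a Brownian motion. It\^o's representation theorem gives a necessary condition: all martingales have to be stochastic integrals with respect to some Brownian motion. Whether this suffices was a long-standing problem, see \cite{StYo80}, and the answer is negative. Dubins, Feldman, Smorodinsky and Tsirelson \cite{DFST96} obtained a counterexample by an equivalent change of Wiener measure. Tsirelson \cite{Ts97} showed that Walsh's Brownian motion with three rays gives another. Both arguments prove more: these filtrations cannot be realized inside a Brownian filtration in a way that preserves martingales.

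This leaves the question whether such a realization is all that is missing. For filtrations in discrete negative time, Vershik's theory \cite{Ve95,EmSc01} gives a positive answer. For Bernoulli shifts the corresponding statement is Ornstein's factor theorem \cite{Or70}. In continuous time, \'Emery \cite{Em05} gave a positive answer for filtrations which are already known to be Brownian after every time $\epsilon>0$. To the best of our knowledge the general case has remained open, even for subfiltrations of a linear Brownian motion. We show that the answer is positive in all dimensions.

We use the terminology of Beiglb\"ock, Pammer, Schrott and Zhang \cite{BePaScZh23}. They describe a filtered random variable by the law of its iterated prediction process. This turns filtrations into points of a Polish space, in which fixing the law of the variable gives a compact set, and in which time discretization can be studied as an approximation. Compactness and discretization also appear in our treatment of the isomorphism problem. The ways of placing a filtration next to a Brownian motion form a compact space. By discretizing the prediction process, we show that a generic point of this space is an isomorphism.

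\subsection{Brownian and weakly Brownian filtrations}

Filtrations are indexed by $[0,1]$ and satisfy the usual conditions. We write $\Nb=\N\cup\{\infty\}$. A Brownian motion of dimension $\infty$ is a sequence of independent linear Brownian motions.

\begin{definition}
Let $\bF=(\F_t)_{t\in[0,1]}$ be a filtration such that $\F_1$ is countably generated up to null sets, and let $d\in\Nb$.
\begin{enumerate}[label=(\alph*)]
\item $\bF$ is \emph{Brownian} of dimension $d$ if it is generated by a $d$-dimensional Brownian motion.
\item $\bF$ is \emph{weakly Brownian} of dimension $d$ if there is a $d$-dimensional $\bF$-Brownian motion $B$ such that every $Y\in L^2(\F_1)$ can be written as
\begin{equation}\label{eq:PRP}
Y=\E[Y]+\int_0^1H_t\cdot dB_t,\qquad H\text{ predictable},\quad \E\int_0^1|H_t|^2dt<\infty .
\end{equation}
\item $\bF$ is \emph{immersed} in a filtration $\bG$ if $\F_t\subseteq\G_t$ for all $t$ and every $\bF$-martingale is a $\bG$-martingale. It is \emph{immersible} if it is isomorphic to a filtration which is immersed in a Brownian filtration of some dimension $n\in\Nb$.
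\end{enumerate}
\end{definition}

Isomorphisms are isomorphisms of measure algebras which respect the filtrations. Our main result is:

\begin{theorem}\label{thm:main}
A weakly Brownian filtration of dimension $d\in\Nb$ is Brownian of dimension $d$ if and only if it is immersible.
\end{theorem}

The dimension $n$ of the ambient filtration may be larger than $d$. The generating Brownian motion is in general different from $B$.

\subsection{Prediction processes and discretization}\label{ssec:pp}

A filtered random variable $\X=(\bF,X)$ consists of a filtered probability space and an $\F_1$-measurable variable $X$ with values in a Polish space. Its prediction process and the iterates of this process are
\[
\pp_t(\X)=\pp^1_t(\X)=\law(X\,|\,\F_t),\qquad \pp_t^{r+1}(\X)=\law(\pp^r(\X)\,|\,\F_t).
\]
The law of $\pp^\infty(\X)=(\pp^r(\X))_{r\in\N}$ is the \emph{adapted distribution} of $\X$. Weak convergence of adapted distributions defines the \emph{adapted weak topology}, see \cite{HoKe84,BePaScZh23}.

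We call $\X$ \emph{generating} if $\sigma(X)=\F_1$ up to null sets. In this case $\pp_t(\X)=\pi_t(X)$ for a Borel map $\pi_t$. A \emph{copy} of $\X$ in a filtration $\bG$ is a $\G_1$-measurable variable $X'$ with the law of $X$ such that
\begin{equation}\label{eq:copy}
\law(X'\,|\,\G_t)=\pi_t(X')\quad\text{a.s., for all }t\in[0,1].
\end{equation}
Equivalently, $(\bG,X')$ has the adapted distribution of $\X$ (Lemma~\ref{lem:copy}). For instance, let $\W^n$ be the path of an $n$-dimensional Brownian motion with its own filtration. The copies of $\W^n$ in $\bG$ are the $n$-dimensional $\bG$-Brownian motions.

A \emph{bicausal coupling} of generating filtered random variables $\X$ and $\Y$ is the joint law of a copy of $\X$ and a copy of $\Y$ in a common filtration. We write $\Cpl(\X,\Y)$ for the set of these laws. For $[0,1]$-valued variables we put
\begin{align*}
\BW(\X,\Y)&=\inf\big\{\E_\lambda|X-Y| : \lambda\in\Cpl(\X,\Y)\big\},\\
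\delta_n(\X)&=\inf\big\{\E_\lambda|X-\varphi(W)| : \lambda\in\Cpl(\X,\W^n),\ \varphi\text{ Borel with values in }[0,1]\big\}.
\end{align*}
Thus $\delta_n(\X)$ measures how well an $n$-dimensional Brownian motion can determine $X$.

Now let $\bF$ be weakly Brownian, with $B$ as in \eqref{eq:PRP}. Choose a $[0,1]$-valued generator $X$ of $\F_1$ and put $\X=(\bF,X)$. For $k\in\N$ and $t_i=i2^{-k}$, the $k$-th \emph{discretization} is $\X^k=(\bF^k,X)$, where $\F^k_1=\F_1$ and
\begin{equation}\label{eq:discr}
\F^k_t=\sigma\big(\pp_{t_i}(\X)\big)\vee\sigma(B_s:s\le t),\qquad t\in[t_i,t_{i+1}).
\end{equation}
An observer of $\bF^k$ follows $B$ continuously, but reads the prediction process only at the grid times. One always has $\X^k\to\X$ in the adapted weak topology (Proposition~\ref{prop:weak}). Brownian filtrations are those for which the convergence is stronger.

\begin{theorem}\label{thm:criterion}
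Let $\bF$ be weakly Brownian of dimension $d\in\Nb$, and let $\X$ and $\X^k$ be as above. Then
\begin{equation}\label{eq:chain}
\delta_d(\X)\le\inf_k\BW(\X,\X^k)\le\limsup_{k\to\infty}\BW(\X,\X^k)\le2\delta_\infty(\X)\le 2\delta_d(\X).
\end{equation}
Moreover, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\bF$ is Brownian of dimension $d$.
\item $\bF$ is immersible.
\item $\delta_\infty(\X)=0$.
\item $\BW(\X,\X^k)\to0$ as $k\to\infty$.
\item The laws $\law(X,W)$, where $W$ is a $d$-dimensional Brownian motion generating $\bF$, form a dense $G_\delta$-subset of $\Cpl(\X,\W^d)$.
\end{enumerate}
\end{theorem}

Condition (iv) depends only on the adapted distribution of $(\bF,(X,B))$. It plays the part that Vershik's standardness criterion plays in discrete time.

\subsection{Consequences}

Theorem~\ref{thm:criterion} produces generating Brownian motions in situations where no candidate is in sight.

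\begin{corollary}\label{cor:appl}
Let $d\in\N$.
\begin{enumerate}[label=(\alph*)]
\item If $\bF$ is immersed in a Brownian filtration of dimension $d$ and carries a $d$-dimensional Brownian motion, then $\bF$ is Brownian.
\item Let $Y$ be a strong solution of a finite-dimensional equation $dY_t=b_t(Y)dt+\sigma_t(Y)dW_t$ with predictable coefficients and deterministic initial value. Assume uniqueness in law, and that $\sigma_t(Y)$ has rank $d$ for almost all $(t,\omega)$. Then the filtration of $Y$ is Brownian of dimension $d$.
\item Let $\bF_1,\bF_2,\dots$ be Brownian filtrations of dimension $d$, each immersed in the next. Then the filtration which they generate together is Brownian of dimension $d$.
\item Let $W$ be a linear Brownian motion with filtration $\bG$, and let $Y=\int_0^1H\,dW\in L^2$ with $H\ne0$ almost everywhere. Then the filtration of $\pp^\infty(\bG,Y)$ is Brownian of dimension one.
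\end{enumerate}
\end{corollary}

The case $d=\infty$ describes all immersible filtrations, including those which are not weakly Brownian.

\begin{corollary}\label{cor:stable}
A filtration is immersible if and only if its product with an independent Brownian filtration of dimension $\infty$ is Brownian.
\end{corollary}

\begin{remark}
The results also hold on $[0,\infty)$. Indeed, the time change $t\mapsto t/(1-t)$ preserves all notions involved, once $B$ is replaced by $\int_0^{t/(1-t)}(1+s)^{-1}dB_s$.

Some assumption such as \eqref{eq:PRP} is needed in Theorem~\ref{thm:main}. For example, a Brownian motion stopped at time $1/2$ generates an immersible filtration which is not Brownian. Finally, immersible filtrations are cosy in the sense of \cite{Ts97}. We do not decide whether cosiness could replace immersibility in Theorem~\ref{thm:main}.
\end{remark}

\subsection{Related literature}

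The closest earlier result is \'Emery's theorem \cite{Em05}. It concerns filtrations such that, for each $\epsilon>0$, $(\F_t)_{t\ge\epsilon}$ is generated by $\F_\epsilon$ and a Brownian motion. \'Emery characterizes the Brownian ones among them by a self-coupling criterion, and shows that the criterion holds under immersibility. In that setting the possible loss of information sits at the single time $0$. Theorem~\ref{thm:main} makes no assumption on where information is lost. It may happen at uncountably many random times, as in Tanaka's equation. We refer to \cite{Ts98,Em02} for surveys and to \cite{BEKSY98} for more on Tsirelson's method.

The plan of the proof comes from ergodic theory. Condition (iv) is modelled on Ornstein's finitely determined processes \cite{Or70}. Obtaining an isomorphism as a generic joining is an idea of Burton and Rothstein, see \cite{BuKeSe00}.

One of our steps is a density theorem for adapted Brownian motions (Theorem~\ref{thm:dense}). For a Brownian filtration it goes back to \cite{Em05}; see also \cite{CoLi24}, and \cite{BeLa18} for causal couplings in discrete time. We need it for all weakly Brownian filtrations, and prove it by the chattering technique of control theory. The gluing of bicausal couplings is standard, see \cite{BaBePa21} for discrete time. The main new ingredient is \eqref{eq:chain}, which removes the surplus dimensions of the ambient Brownian motion.

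Prediction processes and adapted distributions originate with Knight \cite{Kn75}, Aldous \cite{Al81} and Hoover--Keisler \cite{HoKe84}. We use them in the form given in \cite{BePaScZh23}.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects facts on copies and bicausal couplings. Section~\ref{sec:normal} describes the Brownian motions which can live next to a weakly Brownian filtration.

In Section~\ref{sec:discr} we study the discretizations and prove \eqref{eq:chain}. Section~\ref{sec:dense} contains the density theorem. These two sections are independent of each other.

In Section~\ref{sec:generic} we combine them with Baire's theorem and prove Theorems~\ref{thm:main} and~\ref{thm:criterion}. The corollaries are derived in Section~\ref{sec:appl}. Three routine proofs are postponed to the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}

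Relations between $\sigma$-algebras hold up to null sets. Polish spaces carry a compatible complete metric $\dist\le1$, which on $[0,1]$ is the usual one. Spaces of probability measures carry the weak topology. We write $C_n=C([0,1];\R^n)$, with the product topology if $n=\infty$. When $k$ is fixed, $m=2^k$ and $t_i=i/m$.

To \emph{add a Brownian motion} to $\bG$ means to take the product with an independent Brownian filtration. This preserves martingales and copies.

We use twice that a probability kernel $\kappa$ with values in a Polish space can be represented as $\kappa(s,\cdot)=\law(z(s,U))$, with $z$ measurable and $U$ uniform on $[0,1]$.

\subsection{Copies}

Let $\X=(\bF,X)$ be generating and let $X'$ have the law of $X$. Every $\F_1$-measurable object is a Borel function of $X$, so it has a counterpart which is the same function of $X'$. In particular, $\F^{X'}_t=\sigma(\pi_t(X'))$ defines a filtration $\bF^{X'}$.

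\begin{lemma}\label{lem:copy}
We have $\sigma(\pp_t(\X))=\F_t$, so $\bF^{X'}$ is isomorphic to $\bF$. If $X'$ is $\G_1$-measurable, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $X'$ is a copy of $\X$ in $\bG$.
\item $\bF^{X'}$ is immersed in $\bG$.
\item $(\bG,X')$ and $\X$ have the same adapted distribution.
\end{enumerate}
\end{lemma}

\begin{proof}
A bounded $\F_t$-measurable variable has the form $f(X)$ and equals $\int f\,d\pp_t(\X)$. This gives the first claim.

Since $\pi_t(X')=\law(X'|\F_t^{X'})$, both (i) and (ii) say that $\E[f(X')|\G_t]=\E[f(X')|\F^{X'}_t]$ for all $t$ and all bounded Borel $f$. If this holds, induction on $r$ shows that $\pp^r(\bG,X')$ is the same function of $X'$ as $\pp^r(\X)$ is of $X$, which gives (iii).

Conversely, assume (iii). A prediction process ends in the Dirac mass at the variable. Hence $(X',\law(X'|\G_t))$ has the law of $(X,\pi_t(X))$, which gives (i).
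\end{proof}

\subsection{Bicausal couplings}

Let $\nu,\nu'$ be probabilities on Polish spaces. The set $\Pi(\nu,\nu')$ of their couplings is compact and metrizable. The next two lemmas are proved in the appendix.

\begin{lemma}\label{lem:lusin}
If $u,v$ are Borel maps into Polish spaces and $F$ is bounded and continuous, then $\lambda\mapsto\int F(u(x),v(y))\,d\lambda$ is continuous on $\Pi(\nu,\nu')$.
\end{lemma}

\begin{lemma}[gluing]\label{lem:glue}
Let $\X_1,\X_2,\X_3$ be generating, $\gamma\in\Cpl(\X_1,\X_2)$ and $\lambda\in\Cpl(\X_2,\X_3)$. Then some filtration contains copies $X_1,X_2,X_3$ with $\law(X_1,X_2)=\gamma$ and $\law(X_2,X_3)=\lambda$. In particular, $\law(X_1,X_3)\in\Cpl(\X_1,\X_3)$.
\end{lemma}

Compactness of $\Cpl(\X,\Y)$ can be deduced from the Prohorov theorem of \cite{BePaScZh23}. For generating variables there is a direct argument.

\begin{lemma}\label{lem:compact}
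Let $\X,\Y$ be generating. A coupling $\lambda$ of $\law(X)$ and $\law(Y)$ is bicausal if and only if
\begin{equation}\label{eq:bicausal}
\E_\lambda\Big[\big(f(X)-\E[f(X)|\F^X_t]\big)\,a\,b\Big]=0=\E_\lambda\Big[\big(g(Y)-\E[g(Y)|\F^Y_t]\big)\,a\,b\Big]
\end{equation}
for all $t$, all bounded Borel $f,g$, and all bounded $a,b$ which are measurable with respect to $\F^X_t$ and $\F_t^Y$ respectively. The set $\Cpl(\X,\Y)$ is nonempty, compact and metrizable.
\end{lemma}

\begin{proof}
Necessity is clear. Conversely, \eqref{eq:bicausal} yields $\E[f(X)|\F^X_t\vee\F^Y_t]=\E[f(X)|\F^X_t]$, and likewise for $Y$. By reverse martingale convergence and right-continuity of $\bF^X$ and $\bF^Y$, these identities pass to the right-continuous version of $(\F^X_t\vee\F^Y_t)_t$. So $X$ and $Y$ are copies in that filtration.

Each equation in \eqref{eq:bicausal} has the form $\int u(x)v(y)\,d\lambda=0$ with bounded Borel $u,v$. By Lemma~\ref{lem:lusin} it defines a closed set. The product coupling satisfies all of these equations.
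\end{proof}

For $\lambda\in\Pi(\nu,\nu')$ we put
\[
\alpha(\lambda)=\inf_\varphi\int\dist(x,\varphi(y))\,d\lambda,\qquad
\beta(\lambda)=\inf_\psi\int\dist(\psi(x),y)\,d\lambda,
\]
where $\varphi$ and $\psi$ range over Borel maps. By Lemma~\ref{lem:lusin}, $\alpha$ and $\beta$ are upper semicontinuous. We have $\alpha(\lambda)=0$ if and only if $x$ is $\lambda$-a.s.\ a Borel function of $y$, and symmetrically for $\beta$.

If $x$ ranges over $[0,1]$, continuous maps $\varphi$ give the same infimum, as they are dense in $L^1(\nu')$. Note that $\delta_n(\X)$ is the infimum of $\alpha$ over $\Cpl(\X,\W^n)$. Adding independent coordinates shows that $\delta_n$ decreases in $n\in\Nb$. Approximating $\varphi$ by functions of finitely many coordinates then gives
\begin{equation}\label{eq:deltainf}
\delta_\infty(\X)=\inf_{n\in\N}\delta_n(\X).
\end{equation}

\section{Brownian motions next to a weakly Brownian filtration}\label{sec:normal}

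In this section $\X=(\bF,X)$ is generating and $\bF$ is weakly Brownian of dimension $d\in\Nb$. We consider a copy of $\X$ in a filtration $\bG$ and denote it again by $X$. The corresponding process $B$ is a $\bG$-Brownian motion.

The first lemma says that a Brownian motion orthogonal to $B$ carries no information on $X$. It rests on \eqref{eq:PRP}.

\begin{lemma}\label{lem:product}
Let $\xi$ be a finite-dimensional process such that $(B,\xi)$ is a $\bG$-Brownian motion. Then
\[
\law(X,\xi\,|\,\G_t)=\pi_t(X)\otimes\law(\xi\,|\,\xi_{\cdot\wedge t}),\qquad t\in[0,1].
\]
In particular, $X$ and $\xi$ are independent, and $\law(X\,|\,\G_t\vee\sigma(\xi))=\pi_t(X)$.
\end{lemma}

\begin{proof}
Let $f,g$ be bounded and Borel. By immersion and \eqref{eq:PRP}, $\E[f(X)|\G_t]$ is a constant plus a stochastic integral with respect to $B$. Likewise, $\E[g(\xi)|\G_t]$ is a constant plus a stochastic integral with respect to $\xi$. These bounded martingales have zero covariation, so their product is a martingale. This is the stated formula.

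For $t=0$ it gives independence, since $\F_0$ is trivial by \eqref{eq:PRP}. For bounded $\G_t$-measurable $G$ it gives
\[
\E[f(X)g(\xi)G]=\E\big[\E[f(X)|\F^X_t]\,g(\xi)\,G\big],
\]
which is the last claim.
\end{proof}

For $n\in\N$, let $\mathcal K_n$ be the convex set of real $n\times d$ matrices $\rho$ with $\rho\rho^\top\le I$, equipped with the Hilbert--Schmidt norm. Put $\sigma(\rho)=(I-\rho\rho^\top)^{1/2}$. If $\xi$ is $n$-dimensional, $(B,\xi)$ is a $\bG$-Brownian motion and $\rho$ is a predictable $\mathcal K_n$-valued process, then
\[
W[\rho]=\int_0^\cdot\rho_s\,dB_s+\int_0^\cdot\sigma(\rho_s)\,d\xi_s
\]
is a $\bG$-Brownian motion by L\'evy's theorem. The map $\sigma$ is bounded and continuous. So by Doob's inequality, convergence of $\rho$ in $L^2(dt\otimes\P)$ implies convergence of $W[\rho]$ in $L^2(\P;C_n)$.

We call $\rho$ \emph{$k$-simple} if, on each interval $(t_i,t_{i+1}]$, it equals a $\G_{t_i}$-measurable matrix $\rho_i$.

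\begin{lemma}\label{lem:normal}
Let $W$ be a $\bG$-Brownian motion of dimension $n\in\N$. After adding a Brownian motion to $\bG$, there are $\xi$ as above and $k$-simple processes $\rho^k$ such that $W[\rho^k]\to W$ in $L^2(\P;C_n)$. The initial matrices $\rho^k_0$ can be taken equal to any given element of $\mathcal K_n$.
\end{lemma}

\begin{proof}
By the Kunita--Watanabe inequality, $d\langle W,B\rangle_t=\rho_t\,dt$ with $\rho$ predictable. The joint covariation of $(W,B)$ is positive semidefinite, so we may assume $\rho_t\in\mathcal K_n$. Write $\sigma=\sigma(\rho)$. The martingale $N=W-\int\rho\,dB$ satisfies $\langle N,B\rangle=0$ and $d\langle N\rangle=\sigma^2dt$.

Add an $n$-dimensional Brownian motion $\tilde\xi$, let $\sigma^\dagger$ be the pseudo-inverse of $\sigma$, and put
\[
\xi=\int\sigma^\dagger\,dN+\int(I-\sigma^\dagger\sigma)\,d\tilde\xi .
\]
Then $(B,\xi)$ is a Brownian motion and $N=\int\sigma\,d\xi$, that is, $W=W[\rho]$.

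For $i\ge1$ let $\rho^k_i=2^k\int_{t_{i-1}}^{t_i}\rho_s\,ds$. These matrices lie in $\mathcal K_n$ by convexity. Whichever fixed element is used for $\rho^k_0$, we have $\rho^k\to\rho$ in $L^2(dt\otimes\P)$.
\end{proof}

\section{Discretization}\label{sec:discr}

The goal of this section is to prove \eqref{eq:chain}. Throughout, $\X$ and $\X^k$ are as in Section~\ref{ssec:pp}, and $Z_i=\pp_{t_i}(\X)$.

By Lemma~\ref{lem:copy}, $\F^k_{t_i}=\F_{t_i}$. On $[t_i,t_{i+1})$ the filtration $\bF^k$ is generated by $\F_{t_i}$ and an independent Brownian motion. Hence it is right-continuous. Clearly $\X^k$ is generating.

\subsection{Adapted weak convergence}

We first record that the adapted weak topology sees no obstruction. This fact explains the criterion, but is not needed for its proof.

\begin{proposition}\label{prop:weak}
We have $\X^k\to\X$ in the adapted weak topology.
\end{proposition}

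\begin{proof}
An adapted function is built from bounded continuous functions of $X$ by finitely many bounded continuous compositions and conditional expectations. By \cite[Section~7]{BePaScZh23}, adapted weak convergence follows if the expectations converge for all adapted functions whose conditioning times lie in a given dense set containing $1$. Take the dyadic times. For large $k$ we have $\F^k_t=\F_t$ at the finitely many times involved, so the function has the same value on $\X^k$ and on $\X$.
\end{proof}

\subsection{Discretizing a coupling}

Suppose that a Brownian motion approximately determines $X$. We show that a nearby Brownian motion is bicausally coupled to $\X^k$, so that it can serve as a link between $\X$ and $\X^k$.

\begin{proposition}\label{prop:upper}
For every $n\in\N$ we have $\limsup_k\BW(\X,\X^k)\le2\delta_n(\X)$.
\end{proposition}

\begin{proof}
Let $\lambda\in\Cpl(\X,\W^n)$ and let $\varphi:C_n\to[0,1]$ be continuous. Realize $\lambda$ by a pair $(X,W)$ in a filtration $\bG$. Take $\xi$ and $\rho^k$ from Lemma~\ref{lem:normal} and put $W^k=W[\rho^k]$. We claim that
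\begin{equation}\label{eq:key}
\law(X,W^k)\in\Cpl(\X^k,\W^n).
\end{equation}

Define $\G^k_1=\G_1$ and
\[
\G^k_t=\G_{t_i}\vee\sigma(B_s,\xi_s:s\le t),\qquad t\in[t_i,t_{i+1}).
\]
Since $\rho^k$ is $k$-simple, $W^k$ is adapted to $\bG^k$. As $\G^k_t\subseteq\G_t$, it is a $\bG^k$-Brownian motion.

It remains to check that $X$ is a copy of $\X^k$ in $\bG^k$. Fix $t\in[t_i,t_{i+1})$ and put $\mathcal H=\G_{t_i}\vee\sigma(\xi)$. By Lemma~\ref{lem:product}, $\F_1$ and $\mathcal H$ are conditionally independent given $\F_{t_i}$. Since $\F_{t_i}\subseteq\F^k_t\subseteq\F_1$, they are also conditionally independent given $\F^k_t$. Thus
\[
\law(X\,|\,\F^k_t\vee\mathcal H)=\law(X\,|\,\F^k_t).
\]
Because $\F^k_t\subseteq\G^k_t\subseteq\F^k_t\vee\mathcal H$, we get $\law(X|\G^k_t)=\law(X|\F^k_t)$. This proves \eqref{eq:key}.

Now glue $\lambda$ and $\law(X,W^k)$ along their Brownian coordinate. By Lemma~\ref{lem:glue} we obtain a bicausal coupling of $\X$ and $\X^k$, and the triangle inequality gives
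\[
\BW(\X,\X^k)\le\E_\lambda|X-\varphi(W)|+\E|\varphi(W^k)-X| .
\]
The right-hand side converges to $2\E_\lambda|X-\varphi(W)|$. Take the infimum over $\lambda$ and $\varphi$.
\end{proof}

\subsection{Removing the discrete information}

Apart from $B$, the filtration $\bF^k$ receives information only at the grid times. This information can be produced by independent uniform variables. The martingales of $\bF$ are continuous, so these variables can be fixed in advance.

\begin{proposition}\label{prop:lower}
For every $k\in\N$ we have $\delta_d(\X)\le\BW(\X,\X^k)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a model for $\X^k$.} For $1\le i\le m$ choose a Borel map $z_i$ which represents the conditional law of $Z_i$ given $(Z_{i-1},B_{\cdot\wedge t_i})$. Let $\hat B$ be a $d$-dimensional Brownian motion and let $U=(U_1,\dots,U_m)$ consist of independent uniform variables, independent of $\hat B$. Put
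\[
\mathcal D_t=\sigma(\hat B_s:s\le t)\vee\sigma(U_i:t_i\le t),
\]
and let $\mathbb D$ be the generating filtered random variable $((\mathcal D_t)_t,(\hat B,U))$. Define
\[
\hat Z_0=\law(X),\qquad \hat Z_i=z_i(\hat Z_{i-1},\hat B_{\cdot\wedge t_i},U_i).
\]

The increments of $B$ after $t_{i-1}$ are independent of $\F_{t_{i-1}}$, and $Z_0,\dots,Z_{i-1}$ are functions of $Z_{i-1}$. Induction on $i$ therefore shows that $(\hat B,\hat Z_0,\dots,\hat Z_m)$ has the law of $(B,Z_0,\dots,Z_m)$. In particular, $\hat Z_m$ is the Dirac mass at a variable $\hat X=x(\hat B,U)$. Moreover, $\hat B$ and $\hat Z_i$ are the same functions of $\hat X$ as $B$ and $Z_i$ are of $X$.

For $t\in[t_i,t_{i+1})$, the variable $\hat X$ is a function of the $\mathcal D_t$-measurable pair $(\hat Z_i,\hat B_{\cdot\wedge t})$, of the increments of $\hat B$ after $t$, and of $U_{i+1},\dots,U_m$. These increments and uniform variables are independent of $\mathcal D_t$. Hence
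\[
\law(\hat X\,|\,\mathcal D_t)=\law(\hat X\,|\,\hat Z_i,\hat B_{\cdot\wedge t}).
\]
By \eqref{eq:discr}, $\hat X$ is a copy of $\X^k$ in $(\mathcal D_t)_t$.

\emph{Step 2: fixing $U$.} Let $\epsilon>0$. Glue an almost optimal element of $\Cpl(\X,\X^k)$ with $\law(\hat X,(\hat B,U))\in\Cpl(\X^k,\mathbb D)$. This gives a filtration $\bG$ containing a copy $X$ of $\X$ and a copy $(\hat B,U)$ of $\mathbb D$, with
\[
\E|X-x(\hat B,U)|\le\BW(\X,\X^k)+\epsilon .
\]

Every bounded continuous $\bG$-martingale $N$ remains a martingale for $(\G_t\vee\sigma(U))_t$. Indeed, let $t_{i-1}\le s<t<t_i$. Then $U_1,\dots,U_{i-1}$ are $\G_s$-measurable, while $(U_i,\dots,U_m)$ is independent of $\G_t$. Thus $\E[N_t-N_s\,|\,\G_s\vee\sigma(U)]=0$. By continuity this extends to $t=t_i$, and then to all $s<t$.

Apply this to the martingales $\E[f(X)|\G_t]$ and $\E[g(\hat B)|\G_t]$, for bounded Borel $f,g$. They are continuous and start from constants, by \eqref{eq:PRP} and by It\^o's representation theorem. It follows that conditioning on an event $\{U\in A\}$ of positive probability preserves the laws of $X$ and $\hat B$, as well as the equations \eqref{eq:bicausal}. In other words,
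\[
\law(X,\hat B\,|\,U\in A)\in\Cpl(\X,\W^d).
\]

Finally, approximate $x(\hat B,U)$ within $\epsilon$ in $L^1$ by $\sum_j1_{A_j}(U)\varphi_j(\hat B)$. Here $(A_j)_j$ is a finite Borel partition into sets of positive measure, and the $\varphi_j$ take values in $[0,1]$. Then
\[
\delta_d(\X)\le\sum_j\P(U\in A_j)\,\E\big[|X-\varphi_j(\hat B)|\,\big|\,U\in A_j\big]\le\BW(\X,\X^k)+2\epsilon .\qedhere
\]
\end{proof}

\section{Density of adapted Brownian motions}\label{sec:dense}

In a bicausal coupling the Brownian motion may use randomness from outside $\bF$. We show that this randomness can be imitated by fine oscillations of $B$. Immersibility is not assumed in this section.

\begin{theorem}\label{thm:dense}
Let $\X=(\bF,X)$ be generating, with $\bF$ weakly Brownian of dimension $d\in\Nb$. The laws $\law(X,W)$, where $W$ is a $d$-dimensional $\bF$-Brownian motion, are dense in $\Cpl(\X,\W^d)$.
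\end{theorem}

\begin{proof}
Let $\mathcal C$ be the closure of the set of these laws. Realize a given element of $\Cpl(\X,\W^d)$ by $(X,W)$ in a filtration $\bG$. We assume $d<\infty$ until Step~4.

\emph{Step 1: splitting $B$.} By the singular value decomposition, $\mathcal K_d$ is the convex hull of the orthogonal matrices. Hence it has arbitrarily fine finite nets consisting of averages
\begin{equation}\label{eq:average}
\rho=\tfrac1p(O_1+\dots+O_p),\qquad O_1,\dots,O_p\text{ orthogonal},
\end{equation}
with a common $p\ge2$. Since $\mathcal C$ is closed, Lemma~\ref{lem:normal} and rounding to such a net allow us to assume the following: $W=W[\rho]$, the process $\rho$ is $k$-simple, $\rho_0=I$, and the $\rho_i$ take finitely many values, all of the form \eqref{eq:average}.

Let $J=p^{-1/2}(I,\dots,I)^\top$, a $pd\times d$ matrix. Choose a $pd\times(p-1)d$ matrix $K$ such that $(J,K)$ is orthogonal. To each value \eqref{eq:average} associate the $d\times pd$ matrix
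\[
A=p^{-1/2}(O_1,\dots,O_p),
\]
taking $A=J^\top$ for the value $I$. We have $AA^\top=I$ and $AJ=\rho$, and hence $(AK)(AK)^\top=\sigma(\rho)^2$. By polar decomposition, $AK=\sigma(\rho)Q$ for a $d\times(p-1)d$ matrix $Q$ with $QQ^\top=I$. In this way $\rho$ determines $k$-simple processes $A$ and $Q$ with finitely many values.

Add a $(p-1)d$-dimensional Brownian motion $\tilde\eta$ to $\bG$ and put
\[
\eta=\int Q^\top d\xi+\int(I-Q^\top Q)\,d\tilde\eta,\qquad V=JB+K\eta .
\]
Then $(B,\eta)$ is a $\bG$-Brownian motion and $\int Q\,d\eta=\xi$. Consequently
\begin{equation}\label{eq:Psi}
W=\sum_{i=0}^{m-1}A_i\,\big(V_{\cdot\wedge t_{i+1}}-V_{\cdot\wedge t_i}\big)=:\Psi\big(B,\eta,(A_i)_i\big).
\end{equation}
The matrix $A_0=J^\top$ is deterministic and $A_0K=0$. So \eqref{eq:Psi} involves $\eta$ only through $\eta^\circ=\eta_{\cdot\vee t_1}-\eta_{t_1}$.

\emph{Step 2: writing $A_i$ as a function of the prediction process and $\eta$.} Put $Z_i=\pi_{t_i}(X)$. By Lemma~\ref{lem:product}, $X$ and $\eta$ are independent, and $\law(X,\eta^\circ|\G_{t_i})$ is a function of $(Z_i,\eta^\circ_{\cdot\wedge t_i})$. Thus $(A_1,\dots,A_i)$ and $(X,\eta^\circ)$ are conditionally independent given $(Z_i,\eta^\circ_{\cdot\wedge t_i})$. It follows that
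\[
\law(A_i\,|\,X,\eta^\circ,A_1,\dots,A_{i-1})=\law(A_i\,|\,Z_i,\eta^\circ_{\cdot\wedge t_i},A_1,\dots,A_{i-1}).
\]

The variable $\eta_{t_1}$ has no atoms and is independent of $(X,\eta^\circ)$. We extract $m-1$ independent uniform variables from it and use them to sample successively from these kernels. Since $Z_j$ is a function of $Z_i$ for $j\le i$, this gives Borel maps $a_1,\dots,a_{m-1}$ with values in our finite set of matrices such that, with $a_0=A_0$,
\begin{equation}\label{eq:repr}
\law(X,W)=\law\Big(X,\Psi\big(B,\eta,(a_i(Z_i,\eta_{\cdot\wedge t_i}))_i\big)\Big).
\end{equation}

For a probability measure on a Polish space, the sets with null boundary form an algebra which generates the Borel $\sigma$-algebra. So after a change on a set of arbitrarily small probability, each $a_i$ is continuous almost everywhere for the law of $(Z_i,\eta_{\cdot\wedge t_i})$. Such a change alters the right-hand side of \eqref{eq:repr} arbitrarily little in total variation. As $\mathcal C$ is closed, it suffices to show that this right-hand side belongs to $\mathcal C$ when the $a_i$ are almost everywhere continuous.

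\emph{Step 3: imitating $\eta$ within $\bF$.} For $l\in\N$ and $1\le q\le p$ put
\[
I^l_q=\bigcup_{j=0}^{l-1}\Big(\frac jl+\frac{q-1}{pl},\ \frac jl+\frac q{pl}\Big],\qquad
V^l=\Big(\sqrt p\int_0^\cdot1_{I^l_q}\,dB\Big)_{q=1}^p,\qquad \eta^l=K^\top V^l .
\]
Then $J^\top V^l=B$, so $V^l=JB+K\eta^l$. The processes $V^l$ are centered Gaussian and tight by Kolmogorov's criterion. Their covariances converge to those of a $pd$-dimensional Brownian motion. Hence $(B,\eta^l)\to(B,\eta)$ in law.

This convergence extends to $\tilde X=(X,B,Z_1,\dots,Z_{m-1})$. Indeed, let $f,g$ be bounded and continuous and write $h(B)=\E[f(\tilde X)|B]$. Since $\eta^l$ is a function of $B$,
\[
\E[f(\tilde X)g(\eta^l)]=\E[h(B)g(\eta^l)]\longrightarrow\E[f(\tilde X)]\,\E[g(\eta)],
\]
as one sees by approximating $h$ in $L^1$ by bounded continuous functions. Together with tightness this gives $(\tilde X,\eta^l)\to(\tilde X,\eta)$ in law.

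Define
\[
W^l=\Psi\big(B,\eta^l,(a_i(Z_i,\eta^l_{\cdot\wedge t_i}))_i\big).
\]
By the continuous mapping theorem, $\law(X,W^l)$ converges to the right-hand side of \eqref{eq:repr}.

The matrix $a_i(Z_i,\eta^l_{\cdot\wedge t_i})$ is $\F_{t_i}$-measurable and has the form $p^{-1/2}(O_{i,1},\dots,O_{i,p})$ with orthogonal blocks. On $(t_i,t_{i+1}]\cap I^l_q$ we have $dW^l=O_{i,q}\,dB$. So $W^l$ is the integral of a predictable orthogonal matrix with respect to $B$, and therefore an $\bF$-Brownian motion. This completes the proof for finite $d$.

\emph{Step 4: the case $d=\infty$.} Since $C_\infty$ carries the product topology, it suffices to fix $n\in\N$ and to approximate the joint law of $X$ and the first $n$ coordinates of $W$. By Lemma~\ref{lem:normal} and rounding, we may assume that these coordinates equal $W[\rho]$, where $\rho$ is $k$-simple, has finitely many values, vanishes outside its first $r\ge n$ columns, and satisfies $\rho_0=(I,0)$.

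Put $\eta=\xi$, $V=(B^1,\dots,B^r,\eta)$ and $A_i=(\rho_i,\sigma(\rho_i))$, keeping only the first $r$ columns of $\rho_i$. Then \eqref{eq:Psi} holds for the first $n$ coordinates of $W$. It involves only $\eta^\circ$ because $\sigma(\rho_0)=0$. Step~2 is unchanged.

In Step~3 take $\eta^l=(B^{l+1},\dots,B^{l+n})$ for $l\ge r$. Again $(B,\eta^l)\to(B,\eta)$ in law, and the convergence argument is the same. Now $(B^1,\dots,B^r,\eta^l)$ is itself a Brownian motion and $a_ia_i^\top=I$. Hence $W^l$ is an $n$-dimensional $\bF$-Brownian motion. Appending the coordinates $B^j$, $j>l+n$, turns it into one of dimension $\infty$.
\end{proof}

\section{Generic couplings are isomorphisms}\label{sec:generic}

We return to the setting of Theorem~\ref{thm:criterion}. The next proposition shows that accurate couplings, if they exist at all, can be found near every bicausal coupling.

\begin{proposition}\label{prop:alpha}
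Assume $\delta_d(\X)=0$. Then $\{\alpha=0\}$ is a dense $G_\delta$-subset of $\Cpl(\X,\W^d)$.
\end{proposition}

\begin{proof}
We equip $[0,1]\times C_d$ with the sum of the two metrics. Let $D$ be the bounded Lipschitz distance between laws on this space. Fix $\lambda\in\Cpl(\X,\W^d)$ and $\epsilon>0$. We construct a bicausal coupling $\lambda'$ with
\begin{equation}\label{eq:goal}
\alpha(\lambda')<\epsilon\qquad\text{and}\qquad D(\lambda,\lambda')<3\epsilon .
\end{equation}

By assumption there are $\gamma\in\Cpl(\X,\W^d)$ and a continuous $\varphi:C_d\to[0,1]$ with $\int|x-\varphi(w)|\,d\gamma<\epsilon$. Gluing $\gamma$ and $\lambda$ along $\X$ gives $(W^\circ,X,W)$ such that
\[
\law(X,W^\circ)=\gamma,\qquad\law(X,W)=\lambda,\qquad\law(W^\circ,W)\in\Cpl(\W^d,\W^d).
\]
Apply Theorem~\ref{thm:dense} to the filtration of $W$. It yields Brownian motions $w_l(W)$ in this filtration with $\law(w_l(W),W)\to\law(W^\circ,W)$.

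Next glue $\gamma$ and $\law(w_l(W),W)$ along the coordinate $w_l(W)$. We obtain a triple $(X_l,w_l(W),W)$ with $\law(X_l,w_l(W))=\gamma$ and $\lambda_l:=\law(X_l,W)\in\Cpl(\X,\W^d)$. Then
\[
\alpha(\lambda_l)\le\E|X_l-\varphi(w_l(W))|<\epsilon
\]
and
\[
D(\lambda_l,\lambda)\le 2\epsilon+D\Big(\law\big(\varphi(w_l(W)),W\big),\law\big(\varphi(W^\circ),W\big)\Big).
\]
The last term tends to $0$ because $\varphi$ is continuous. So \eqref{eq:goal} holds with $\lambda'=\lambda_l$ for large $l$.

As $\epsilon$ was arbitrary, each set $\{\alpha<1/j\}$ is dense. These sets are open by upper semicontinuity of $\alpha$. By Lemma~\ref{lem:compact}, Baire's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:criterion} and~\ref{thm:main}]
The inequalities \eqref{eq:chain} follow from Propositions~\ref{prop:upper} and~\ref{prop:lower}, from \eqref{eq:deltainf}, and from the monotonicity of $\delta_n$.

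The implication (i)$\implies$(ii) is trivial. If (ii) holds, Lemma~\ref{lem:copy} shows that the filtration of some Brownian motion $W$ of dimension $n\in\Nb$ contains a copy of $\X$. This copy is a function of $W$, so $\delta_\infty(\X)\le\delta_n(\X)=0$. This is (iii). The implication (iii)$\implies$(iv) follows from \eqref{eq:chain}.

Assume (iv). Then $\delta_d(\X)=0$ by \eqref{eq:chain}. By Proposition~\ref{prop:alpha}, $\{\alpha=0\}$ is a dense $G_\delta$-subset of $\Cpl(\X,\W^d)$. The set $\{\beta=0\}$ is $G_\delta$ by upper semicontinuity, and dense by Theorem~\ref{thm:dense}. Hence $\{\alpha=\beta=0\}$ is a dense $G_\delta$-set.

Let $\lambda$ belong to this set. Since $\beta(\lambda)=0$, we have $\lambda=\law(X,W)$ for a variable $W=w(X)$ on the probability space of $\X$. Since $\alpha(\lambda)=0$, we have $\sigma(W)=\F_1$. Bicausality means that $\bF$ and the filtration $\bF^W$ of $W$ are both immersed in the filtration $\bG$ which they generate together. A bounded $\F_t$-measurable variable $Y$ is therefore a function of $W$ and satisfies
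\[
Y=\E[Y|\G_t]=\E[Y|\F^W_t].
\]
So $\F_t\subseteq\F^W_t$, and the reverse inclusion follows in the same way. Thus $W$ generates $\bF$. Conversely, every $d$-dimensional Brownian motion which generates $\bF$ gives a bicausal coupling with $\alpha=\beta=0$. This proves (v).

Finally, (v) implies (i) because $\Cpl(\X,\W^d)$ is nonempty. Theorem~\ref{thm:main} is the equivalence of (i) and (ii).
\end{proof}

\section{Applications}\label{sec:appl}

To verify \eqref{eq:PRP} we use the following classical fact on the multiplicity of a filtration \cite{DaVa74}. Its proof is recalled in the appendix.

\begin{lemma}\label{lem:rank}
Let $(M^j)_j$ be a finite or countable family of continuous $\bF$-local martingales with $d\langle M^i,M^j\rangle=c^{ij}dt$. Assume that $\F_1$ is countably generated up to null sets, and that constants and square-integrable stochastic integrals with respect to finitely many $M^j$ span a dense subspace of $L^2(\F_1)$. If the matrix $c$ has rank $d\in\Nb$ almost everywhere, then $\bF$ is weakly Brownian of dimension $d$.
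\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:appl}]
(a) Let $W$ generate the ambient filtration and let $B$ be a $d$-dimensional $\bF$-Brownian motion. By immersion, $B=\int O\,dW$ with $OO^\top=I$. The matrix $O$ is square, so $W=\int O^\top dB$. Hence every square-integrable $\bF$-martingale $N$ is a constant plus an integral with respect to $B$. The integrand is $d\langle N,B\rangle/dt$, which can be chosen $\bF$-predictable. So $\bF$ is weakly Brownian and Theorem~\ref{thm:main} applies.

(b) Put $M=Y-Y_0-\int b_t(Y)\,dt$. By uniqueness in law, the law of $Y$ is an extreme point of the set of solutions of its martingale problem. By \cite[Theorem~III.4.29]{JaSh03}, every martingale in the filtration of $Y$ is therefore a constant plus an integral with respect to $M$. As $M$ is a local martingale in the filtration of $W$, the filtration of $Y$ is immersed in that of $W$. It is weakly Brownian of dimension $d$ by Lemma~\ref{lem:rank}, and Theorem~\ref{thm:main} applies.

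(c) Let $\bF$ be the generated filtration and let $W_j$ generate $\bF_j$. By martingale convergence, each $\bF_j$ is immersed in $\bF$. The argument in (a) shows that $B=W_1$ satisfies \eqref{eq:PRP} in every $\bF_j$. The variables of the form \eqref{eq:PRP} constitute a closed subspace of $L^2$, so $B$ satisfies \eqref{eq:PRP} in $\bF$. A $[0,1]$-valued generator $X$ of $\F_1$ is the $L^1$-limit of $\E[X|W_j]$, and each $W_j$ is an $\bF$-Brownian motion. Hence $\delta_d(\X)=0$, and Theorem~\ref{thm:criterion} applies.

(d) Let $\bF$ be the filtration of $\pp^\infty=\pp^\infty(\bG,Y)$. By \cite[Section~4.2]{BePaScZh23}, the conditional law of the path $\pp^\infty$ given $\G_t$ is a function of $\pp^\infty_t$. So $\bF$ is immersed in $\bG$. The martingale $M=\int H\,dW$ is the barycenter of $\pp^1$ and thus $\bF$-adapted. The same is then true of the Brownian motion $\int(d\langle M\rangle/dt)^{-1/2}dM$. Now apply (a).
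\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
A filtration is immersed in its product with any independent filtration. This gives one implication.

Conversely, let $\bF$ be immersed in a Brownian filtration and let $W$ be an independent Brownian motion of dimension $\infty$. The product of $\bF$ with the filtration of $W$ is again immersible. Choose countably many bounded $\bF$-martingales whose terminal values are dense in $L^2(\F_1)$. By immersion they are continuous, start from constants and have absolutely continuous covariations. Add the coordinates of $W$ to this family.

The product of one of these terminal values with a bounded function of finitely many coordinates of $W$ is a constant plus a stochastic integral with respect to the family, by integration by parts. Such products are total in $L^2$. Hence Lemma~\ref{lem:rank} applies with $d=\infty$, and Theorem~\ref{thm:main} shows that the product filtration is Brownian.
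\end{proof}

\begin{example}
By Kolmogorov's extension theorem there is a sequence of linear Brownian motions with $W_j=\int\operatorname{sgn}(W_{j+1})\,dW_{j+1}$ for all $j\in\N$. Each $W_j$ generates the filtration of $|W_{j+1}|$, so each step adds the signs of infinitely many excursions. By Corollary~\ref{cor:appl}(c), the filtration of the entire sequence is generated by a single linear Brownian motion.
\end{example}

\appendix
\section{Omitted proofs}

\begin{proof}[Proof of Lemma~\ref{lem:lusin}]
Let $\epsilon>0$. By Lusin's theorem there are compact sets $L,L'$ with $\nu(L),\nu'(L')>1-\epsilon$ on which $u$ and $v$, respectively, are continuous. By Tietze's theorem, the restriction of $F(u(x),v(y))$ to $L\times L'$ has a continuous extension bounded by $\|F\|_\infty$. For every $\lambda\in\Pi(\nu,\nu')$, the integrals of the two functions differ by at most $4\epsilon\|F\|_\infty$. So the map in question is a uniform limit of continuous maps.
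\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Choose $(X_1,X_2,X_3)$ with the required two-dimensional laws, such that $X_1$ and $X_3$ are conditionally independent given $X_2$. For $j=1,2,3$ let $a_j$ be bounded and $\F^{X_j}_t$-measurable. Since $\lambda$ is bicausal, $a_3$ and $X_2$ are conditionally independent given $\F^{X_2}_t$. Therefore
\[
\E[a_3\,|\,X_1,X_2]=\E[a_3\,|\,X_2]=\E[a_3\,|\,\F^{X_2}_t]=:a_2' .
\]
Let $j\in\{1,2\}$ and $N=f(X_j)-\E[f(X_j)|\F^{X_j}_t]$ with $f$ bounded and Borel. Since $\gamma$ is bicausal,
\[
\E[Na_1a_2a_3]=\E[Na_1a_2a_2']=0 .
\]
The case $j=3$ is symmetric. As in the proof of Lemma~\ref{lem:compact}, all three variables are copies in the right-continuous version of $(\F^{X_1}_t\vee\F^{X_2}_t\vee\F^{X_3}_t)_t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Choose $c$ predictable. For almost every $(t,\omega)$ it defines a positive semidefinite form on finitely supported vectors. Apply the Gram--Schmidt procedure to the coordinate vectors, discarding vectors of length zero. This gives $d$ predictable, finitely supported vectors $e^1,e^2,\dots$ which are orthonormal for $c$ and span all finitely supported vectors modulo null vectors.

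Put $B^j=\int e^j\cdot dM$. For an infinite family, this integral is the $L^2$-sum over the predictable sets on which the support of $e^j$ ends at a given index. By L\'evy's theorem, $B$ is a Brownian motion. A square-integrable integral $\int H\cdot dM$ as in the statement equals $\sum_j\int(H^\top ce^j)\,dB^j$, since the difference has zero quadratic variation. The variables of the form \eqref{eq:PRP} thus constitute a dense subspace of $L^2(\F_1)$. By It\^o's isometry this subspace is closed.
\end{proof}

\end{document}
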